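# Stable Type I singularities of the Yang–Mills flow in every supercritical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Weinkove's shrinking soliton on $\mathbb R^k$, $5\le k\le 9$, is nonlinearly stable under arbitrary small perturbations, with no symmetry assumption. We also prove that its product with $\mathbb R^{d-k}$ is a stable singularity model. On every $SO(k)$-bundle over every closed Riemannian manifold of dimension $d\ge k$, there is an open set of connections whose Yang–Mills flow develops a single Type I singularity with an explicit universal profile. The same holds for many other structure groups. For $d\ge 8$ these include all classical simple groups except those with Lie algebra $\mathfrak{su}(2)$ or $\mathfrak{su}(3)$.

## 1. Introduction

Let $G$ be a compact Lie group with an invariant inner product on its Lie algebra $\mathfrak g$. The Yang–Mills flow on a principal $G$-bundle $P$ over a Riemannian manifold $(M^d,g)$ is
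$$\partial_tA=-d_A^*F_A. \tag{1}$$
On closed manifolds it has no finite-time singularities if $d\le4$ [Rå, Wa]. It can have them if $d\ge5$ [Na, Gr, Ga]. We study which singularities survive perturbation of the initial data.

Identify $\mathfrak{so}(k)$ with $\Lambda^2\mathbb R^k$ by $(u\wedge v)\xi=\langle u,\xi\rangle v-\langle v,\xi\rangle u$. For $5\le k\le9$ put
$$c_1=\sqrt{(k-2)/8}\in(\tfrac12,1),\qquad c_2=8c_1(1-c_1)(2c_1-1)>0 .$$
With $\mathbf e_i$ the standard basis of $\mathbb R^k$, define for $v>0$
$$W_v=\sum_{i=1}^k\frac{\mathbf e_i\wedge y}{c_1|y|^2+c_2v}\,dy^i,\qquad W=W_{v=1}. \tag{2}$$
Weinkove [We] showed that $W_{T-t}$ solves (1) on $\mathbb R^k$. We also use (2) on $\mathbb R^d=\mathbb R^k_y\times\mathbb R^l_z$, where $l=d-k$, and there we allow $v$ to be a positive function of $z$.

### Previous results

* Donninger and Schörkhuber [DS] proved that $W$ is nonlinearly stable under *equivariant* perturbations for $k=5$. Glogić and Schörkhuber [GS] extended this to $5\le k\le9$.
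* Without symmetry, Kim and Lee [KL] proved stability of $W$ on $\mathbb R^k$ up to an undetermined finite codimension.
* Greilhuber and Wallauch [GW] recently proved *linear* mode stability without symmetry for $k=5$ and $G=SO(5)$, with the help of computer algebra. Variational notions of stability were introduced earlier in [CZ, KS].
* For $d\ge10$ there are no equivariant shrinkers [BW]. For $d\ge11$, equivariant Type II blowup was constructed in [BDG, Yi].

To my knowledge, no open set of initial data with an identified singularity was known in the space of all connections, in any dimension.

### New results

Call a subalgebra $\mathfrak{so}(k)\subset\mathfrak g$ **admissible** if the complexification of its orthogonal complement is a sum of trivial, spin and half-spin representations. Examples are:

| $\mathfrak g$ | $k$ | embedding |
|---|---|---|
| $\mathfrak{so}(k)$ | $5,\dots,9$ | identity |
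| $\mathfrak{sp}(N)$, $N\ge2$ | 5 | $\mathfrak{so}(5)\cong\mathfrak{sp}(2)$ |
| $\mathfrak{su}(N)$ or $\mathfrak u(N)$, $N\ge4$ | 6 | $\mathfrak{so}(6)\cong\mathfrak{su}(4)$ |
| $\mathfrak{so}(N)$, $N\ge8$ | 8 | a half-spin representation |
| $\mathfrak f_4$ | 9 | $\mathfrak f_4=\mathfrak{so}(9)\oplus\mathbb R^{16}$ |

Let $\mathcal L$ be the linearisation at $W$ in similarity variables and DeTurck gauge; see (5).

**Theorem A (linear stability).** *Let $5\le k\le9$ and let $\mathfrak{so}(k)\subset\mathfrak g$ be admissible. On $\mathfrak g$-valued 1-forms on $\mathbb R^k$, the only nonpositive eigenvalues of $\mathcal L$ are $-1$, with multiplicity one, and $-\frac12$, with multiplicity $k$. They come from translations in time and space.*

Define
$$\gamma=2c_2\,\frac{\int_0^\infty (c_1r^2+c_2)^{-5}r^{k+1}e^{-r^2/4}\,dr}{\int_0^\infty (c_1r^2+c_2)^{-4}r^{k+1}e^{-r^2/4}\,dr}>0 .$$
In the next theorem, either $M$ is closed and $P$ is arbitrary, or $M=\mathbb R^d$ and $P$ is trivial. On $\mathbb R^d$, a smooth connection is understood to be bounded together with each of its derivatives.

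**Theorem B (stable blowup).** *Let $5\le k\le\min(d,9)$ and let $\mathfrak{so}(k)\subset\mathfrak g$ be admissible. There is a nonempty set $\mathcal U$ of smooth connections on $P$, open in the $C^0$ topology, such that the flow from any $A_0\in\mathcal U$ has a finite maximal time $T$ and satisfies (a) and (b) for some $x_*\in M$.*

*(a) As $t\to T$, we have $(T-t)\sup_M|F_{A(t)}|\to\sup|F_W|$, and the curvature stays bounded on compact subsets of $M\setminus\{x_*\}$.*

*(b) There are gauge transformations $\mathsf g(t)$, a trivialisation near $x_*$, and coordinates $(y,z)$ centred at $x_*$ and orthonormal there, with the following property. For every $N\ge0$ and all $t$ near $T$, uniformly on a fixed neighbourhood of $x_*$,*
$$(T-t)^{\frac{N+1}2}\left|\partial^N\big(\mathsf g(t)^*A(t)-W_{v(\cdot,t)}\big)\right|\le C_N\begin{cases}(T-t)^\kappa,&d=k,\\ |\log(T-t)|^{-1/3},&d>k.\end{cases}$$
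*Here $\kappa>0$, and*
$$v(z,t)=T-t+\frac{|z|^2}{4\gamma\,|\log(T-t)|}, \tag{3}$$
*the last term being absent if $d=k$. In particular, the tangent flow at $(x_*,T)$ is $W\times\mathbb R^{d-k}$.*

*The set $\mathcal U$ has two further properties.*

*(c) If $M=\mathbb R^k$, then $W\in\mathcal U$, and (b) holds uniformly on $\mathbb R^k$ with $y=x-x_*$. Moreover $(T,x_*)\to(1,0)$ as $\|A_0-W\|_{L^\infty}\to0$.*

*(d) If $M$ is closed, then $\mathcal U$ is dense in the $W^{1,p}$ topology for $1\le p<d/2$, and so in the energy topology $W^{1,2}$.*

Part (c) removes the symmetry assumption from [DS, GS] in every dimension where the soliton exists. Taking $k=5$ gives stable Type I blowup in every dimension $d\ge5$, including those with no equivariant shrinker.

Some hypothesis on $\mathfrak g$ is needed: Theorem A is false for the standard embedding $\mathfrak{so}(k)\subset\mathfrak{so}(k+1)$ (Remark 3.2). We do not claim that all stable singularities are of the above form, and we prove nothing for $SU(2)$ or $SU(3)$.

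### Method

For Theorem A we return to the gauge-invariant Hessian and fix the gauge separately on each sphere $|y|=r$. In suitable gauges the Hessian becomes a sum of nonnegative terms. The proof needs no computer calculation.

Theorem B follows by iterating one renormalisation step. The logarithmic correction in (3) and the cubic weight in Section 5 come from the theory of the semilinear heat equation [BK, MZ]. For that equation, Merle, Raphaël and Szeftel [MRS] constructed such profiles over a nonconstant self-similar solution. Barriers combined with Kato's inequality were applied to $\mathcal L$ in [KL]. For a Ricci flow counterpart of the case $d=k$, see [KO].

## 2. The linearised operator

Repeated indices are summed, $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, and norms of forms are sums over increasing multi-indices. For a connection $A$ with covariant derivative $D$, put $\Delta_A=D_iD_i$ and $(\mathcal F_Aa)_j=[F_{ij},a_i]$.

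Given a reference family $\bar A(s)$, the DeTurck flow for $A=\bar A+a$ is $\partial_sA=-d_A^*F_A-d_Ad_{\bar A}^*a$. Its solutions become solutions of (1) after a gauge transformation, obtained by integrating $\mathsf g^{-1}\partial_s\mathsf g=-d^*_{\bar A}a$. Smooth solutions of (1) are unique; see [DK, §6.3] for these standard facts. By the Weitzenböck formula the DeTurck flow reads
$$\partial_sa=\Delta_{\bar A}a-2\mathcal F_{\bar A}a-\operatorname{Ric}(a)+\mathcal R+a*D_{\bar A}a+a*a*a, \tag{4}$$
where $\mathcal R=-d^*_{\bar A}F_{\bar A}-\partial_s\bar A$ and $*$ denotes a universal bilinear contraction.

Take $\bar A=W_{1-s}$ on $\mathbb R^k$, and set $\tau=-\log(1-s)$ and $u(\tau,y)=\sqrt{1-s}\,a(s,\sqrt{1-s}\,y)$. Since $y\lrcorner W=0$, the linear part of (4) becomes $\partial_\tau u+\mathcal Lu=0$, with
$$\mathcal L=-\Delta_W+\tfrac12y_iD_i+\tfrac12+2\mathcal F_W. \tag{5}$$

This operator makes sense on 1-forms with values in any orthogonal or unitary representation $V$ of $\mathfrak{so}(k)$. In the unitary case we take real parts of inner products. Let $\rho=e^{-|y|^2/4}$. Since $W$ and $F=F_W$ are bounded, $\mathcal L$ is self-adjoint on $L^2_\rho$, has form domain $H^1_\rho$, and has compact resolvent.

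Let $\delta a=-D_ia_i+\frac12y_ia_i$ be the weighted adjoint of $D$. Commuting derivatives gives
$$\langle\mathcal La,a\rangle_\rho=\mathcal Q(a)+\|\delta a\|_\rho^2,\qquad \mathcal Q(a)=\int\big(|d_Wa|^2+\langle\mathcal F_Wa,a\rangle\big)\rho\,dy. \tag{6}$$
The soliton equation is $D_iF_{ij}=\frac12y_iF_{ij}$. The operator associated with $\mathcal Q$ maps $D\phi$ to $(-D_iF_{ij}+\frac12y_iF_{ij})\phi=0$. Hence
$$\mathcal Q(a+D\phi)=\mathcal Q(a)\qquad\text{for }\phi\in C_c^\infty. \tag{7}$$

For $V=\mathfrak{so}(k)$, put $\psi_0=\partial_vW_v|_{v=1}$ and $\psi_i=\mathbf e_i\lrcorner F$ for $1\le i\le k$. These are the known symmetry modes [KL, §2.2]. They are bounded and linearly independent, and
$$\mathcal L\psi_0=-\psi_0,\qquad\mathcal L\psi_i=-\tfrac12\psi_i,\qquad\delta\psi_0=\delta\psi_i=0. \tag{8}$$
Indeed, $\partial_tW_{T-t}$ solves the linearised flow, is covariantly divergence-free, and has no radial component. The statements about $\psi_i$ are the evolution equation $\partial_tF_{ij}=\Delta_AF_{ij}+2[F_{ih},F_{hj}]$ and the soliton equation.

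## 3. Proof of Theorem A

Let $\mathcal E$ be the span of the eigenforms of $\mathcal L$ with eigenvalue $\le0$. It is finite-dimensional and consists of smooth forms. If $V$ is trivial, then $\mathcal L\ge\frac12$. It remains to show that $\mathcal E=0$ for spinors and that $\dim\mathcal E\le k+1$ for $V=\mathfrak{so}(k)$.

### 3.1. Polar form

Put
$$n=k-1,\quad m=k-2,\quad r=|y|,\quad \hat y=y/r,\quad x=\log r,\quad\varrho=r^{k-4}e^{-r^2/4}.$$
A dot denotes $\partial_x$. Let $e_1,\dots,e_n$ be a local orthonormal frame on $S^n$. Split the trivial bundle $\mathbb R^k$ as $\mathbb R\hat y\oplus TS^n$, and let $\nabla$ be the sum of the trivial and Levi-Civita connections. Let $J_j$ denote the action of $\hat y\wedge e_j$.

The flat connection is $\nabla_j+J_j$. On the cylinder $\mathbb R_x\times S^n$, the connection $W$ is therefore
$$D_0=\partial_x,\qquad D_j=\nabla_j+wJ_j,\qquad w=1-\frac{r^2}{c_1r^2+c_2}.$$
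Its curvature is $F_{0j}=\dot wJ_j$ and $F_{ij}=-(1-w^2)\,e_i\wedge e_j$. We use only the following facts:
$$|w|<1,\qquad -1<\dot w<0,\qquad w\text{ has exactly one zero }x_\circ, \tag{9}$$
$$(\varrho\dot w)^{\displaystyle\cdot}+m\varrho(1-w^2)w=0. \tag{10}$$
Here (10) is the soliton equation. For (9), note that $w$ decreases from $1$ to $1-1/c_1\in(-1,0)$ and that $|\dot w|\le1/(2c_1)$.

Write $a=a_0\,dx+a_S$, with tangential part $a_S=(a_1,\dots,a_n)$. Then $\mathcal Q(a)=\int I\varrho\,dx$, where
$$I=\int_{S^n}\Big(\sum_j|\dot a_j-D_ja_0|^2-2\dot w\langle a_0,J_ja_j\rangle+\sum_{i<j}|D_ia_j-D_ja_i|^2+\langle F_{ij}a_i,a_j\rangle\Big). \tag{11}$$
In this section $\|\cdot\|$ is the norm of $L^2(S^n)$.

**Lemma 3.1.** *Let $a\in\mathcal E$ and let $\phi$ be smooth on $\mathbb R^k\setminus\{0\}$. For radial $\chi\in C_c^\infty(\mathbb R^k\setminus\{0\})$ put $a^\chi=\chi a-D(\chi\phi)$. Suppose that*
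$$\mathcal Q(a^\chi)\ge\int I_+(a^\chi)\,\varrho\,dx\quad\text{for all }\chi,$$
*where $I_+\ge0$ depends at each radius only on the form and its first derivatives on that sphere. Suppose also that $I_+(a-D\phi)\equiv0$ implies $a=D\phi$. Then $a=0$.*

*Proof.* Choose cutoffs equal to 1 on annuli that exhaust $\mathbb R^k\setminus\{0\}$, with $\chi a\to a$ in $H^1_\rho$. By (7), $\mathcal Q(a)\ge\int I_+(a-D\phi)\varrho\,dx$. Since $\langle\mathcal La,a\rangle_\rho\le0$, identity (6) forces $a=D\phi$ and $\delta a=0$.

Now $|\nabla|\phi||\le|a|$. So $\phi$ is bounded near the origin, and $\phi\in H^1_\rho$ by the Gaussian Poincaré inequality. Thus $\|a\|_\rho^2=\langle\phi,\delta a\rangle_\rho=0$. ∎

Below, $\phi$ is chosen sphere by sphere so that $(a-D\phi)_S$ satisfies a linear gauge condition. Since $a^\chi_S=\chi\,(a-D\phi)_S$, the form $a^\chi$ satisfies the same condition. It therefore suffices to bound $\mathcal Q$ below on forms that are supported in an annulus and satisfy the gauge condition.

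### 3.2. Spinors

It suffices to take for $V$ a complex Clifford module of $\mathbb R^k$. Then $\nabla$ is the spin connection, and $\Gamma_j=2J_j$ is Clifford multiplication on $S^n$, with $\Gamma_j^2=-1$.

Let $\mathcal D=\Gamma_j\nabla_j$. The Lichnerowicz formula $\mathcal D^2=\nabla^*\nabla+n(n-1)/4$ and the bound $|\mathcal D\phi|^2\le n|\nabla\phi|^2$ give Friedrich's inequality $\mathcal D^2\ge n^2/4$. As $|w|<1$, the operator $\Gamma_jD_j=\mathcal D-nw/2$ is invertible. We may therefore impose the gauge condition $\Gamma_ja_j=0$.

The second term of (11) then vanishes. For $i\ne j$ we have $F_{ij}=-\frac12(1-w^2)\Gamma_i\Gamma_j$, so
$$\langle F_{ij}a_i,a_j\rangle=\tfrac12(1-w^2)\big(|a_S|^2-|\Gamma_ja_j|^2\big)=\tfrac12(1-w^2)|a_S|^2 .$$
Thus $I\ge0$. If $I\equiv0$, then $a_S=0$ and $D_ja_0=0$, whence $a_0=0$. Lemma 3.1 gives $\mathcal E=0$.

### 3.3. The adjoint representation: notation

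Write $\hat y\wedge X+\omega\in\Lambda^2\mathbb R^k$ as $(X,\omega)$, where $X$ is a 1-form and $\omega$ a 2-form on $S^n$. With $\iota_j$ denoting contraction with $e_j$,
$$D_j(X,\omega)=(\nabla_jX-w\,\iota_j\omega,\ \nabla_j\omega+w\,e_j\wedge X).$$
Put $a_0=(p,q)$ and $a_j=(\alpha_j,\beta_j)$. Define forms of degrees $0,1,2,3$ by
$$f=\iota_j\alpha_j,\qquad b=\iota_j\beta_j,\qquad\sigma=e_j\wedge\alpha_j,\qquad\eta=e_j\wedge\beta_j .$$
For the pure gauge form $a_j=D_j(X,\omega)$, the last three are
$$b=mwX-d^*\omega,\qquad\sigma=dX-2w\omega,\qquad\eta=d\omega. \tag{12}$$

We have $J_ja_j=(-b,\sigma)$. The curvature $F_{ij}$ acts on forms as $(1-w^2)(e_i\wedge\iota_j-e_j\wedge\iota_i)$. Using $e_i\wedge\iota_j+\iota_j\,e_i\wedge{}=\delta_{ij}$, formula (11) becomes
$$\begin{aligned}I={}&\sum_j\|\dot a_j-D_ja_0\|^2+2\dot w\big(\langle p,b\rangle-\langle q,\sigma\rangle\big)+\|\Theta\|^2+\|\Xi\|^2\\&+(1-w^2)\big(\|a_S\|^2-\|f\|^2-\|b\|^2-\|\sigma\|^2-\|\eta\|^2\big),\end{aligned} \tag{13}$$
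where
$$\Theta_{ij}=\nabla_i\alpha_j-\nabla_j\alpha_i-w(\iota_i\beta_j-\iota_j\beta_i),\qquad\Xi_{ij}=\nabla_i\beta_j-\nabla_j\beta_i+w(e_i\wedge\alpha_j-e_j\wedge\alpha_i).$$
Total antisymmetrisation gives
$$\sum_{i<j}e_i\wedge e_j\wedge\Theta_{ij}=d\sigma+2w\eta,\qquad\sum_{i<j}e_i\wedge e_j\wedge\Xi_{ij}=d\eta .$$
Applying Cauchy–Schwarz to each component yields
$$|\Theta|^2\ge\tfrac13|d\sigma+2w\eta|^2,\qquad|\Xi|^2\ge\tfrac16|d\eta|^2,\qquad\sum_j|\beta_j|^2\ge\tfrac13|e_j\wedge\beta_j|^2. \tag{14}$$

We recall the decomposition of forms on the sphere [IT, Fo]. For $0\le j\le n-1$, the eigenspaces $\mathcal C^j_\ell$ of the Hodge Laplacian on coclosed $j$-forms have eigenvalues
$$\Lambda=(\ell+j)(\ell+n-j-1).$$
Here $\ell\ge1$, and $\ell=0$ is also allowed if $j=0$. These spaces are irreducible, pairwise inequivalent $O(k)$-modules, with Young diagrams $(\ell,1^j)$. The space of all $j$-forms is the sum of the spaces $\mathcal C^j_\ell$ and $d\mathcal C^{j-1}_\ell$.

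The group $O(k)$ acts on $\mathbb R^k$ and on $\Lambda^2\mathbb R^k$. It preserves $W$, and hence $\mathcal E$. Let $a$ lie in an irreducible submodule of $\mathcal E$. On each sphere, $p,q,f,b,\sigma,\eta$ belong to the isotypic component of the same type. The gauge changes and cutoffs below preserve this type. There are five cases.

### 3.4. Types other than spherical harmonics

**Case 1: the type is not $\mathcal C^j_\ell$ for any $j\le3$.** All six forms vanish, so $a_0=0$ and $I\ge(1-w^2)\|a_S\|^2$.

**Case 2: type $\mathcal C^3_\ell$.** Of the six forms only $\eta$ can be nonzero. It is coclosed, with $\Lambda\ge4(n-3)\ge4$. By (13) and (14),
$$I\ge\tfrac23w^2\|\eta\|^2+(1-w^2)\big(\|a_S\|^2-\tfrac13\|\eta\|^2\big).$$
Both terms are nonnegative. They vanish identically only if $a=0$.

**Case 3: type $\mathcal C^2_\ell$.** Here $p=f=b=0$, the forms $q$ and $\sigma$ are coclosed with $\Lambda\ge3(n-2)\ge6$, and $\eta$ is exact. By (12), a gauge change $\phi=(0,\omega)$ achieves $\eta=0$.

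The last inequality of (14), applied to $\dot\beta_j-\nabla_jq$, bounds the first term of (13) below by $\frac13\|dq\|^2$. Therefore
$$I\ge2\|q\|^2-2\|q\|\|\sigma\|+2\|\sigma\|^2-\|\sigma\|^2+(1-w^2)\|a_S\|^2\ge\|q\|^2+(1-w^2)\|a_S\|^2 .$$

**Case 4: type $\mathcal C^1_\ell$.** Here $f=\eta=0$, $b$ is coclosed, $\sigma$ is exact, and $\Lambda\ge2m$. For $\phi=(X,dZ)$ with $X,Z\in\mathcal C^1_\ell$, formula (12) gives
$$b=mwX-\Lambda Z,\qquad\sigma=d(X-2wZ).$$
This system has determinant $\Lambda-2mw^2>0$, so we can achieve $b=\sigma=0$. Then
$$I\ge\sum_j\|\dot a_j-D_ja_0\|^2+(1-w^2)\|a_S\|^2 .$$
If the right side vanishes identically, then $a_S=0$ and $D_ja_0=0$. The same determinant shows that $a_0=0$.

By Lemma 3.1, none of these four types occurs in $\mathcal E$.

### 3.5. Spherical harmonics

**Case 5: type $\mathcal C^0_\ell$.** Now $a$ is the image of a spherical harmonic $Y$, with $\|Y\|=1$, under an equivariant map. We claim that
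$$a_0=(u_0\nabla Y,0),\qquad a_j=(u_1Ye_j+u_3\nabla_j\nabla Y,\ u_2\,e_j\wedge\nabla Y) \tag{15}$$
for functions $u_i(x)$ that depend only on the equivariant map.

To see this, recall that $\mathcal C^0_\ell$ restricts to $O(n)$ as $\bigoplus_{i\le\ell}S^i_0$, where $S^i_0$ denotes trace-free symmetric tensors. The fibre in which $a$ takes values is
$$(S_0^1\oplus\Lambda^2)\oplus(S^0_0\oplus\Lambda^2\oplus S_0^2)\oplus(S_0^1\oplus\Lambda^3\oplus[2,1]).$$
By Frobenius reciprocity, the space of equivariant maps on a sphere has dimension $1$, $3$ or $4$ according as $\ell=0$, $\ell=1$ or $\ell\ge2$. Formula (15) supplies all of them, with $u_3=0$ if $\ell\le1$.

If $\ell\ge2$, we remove $u_3$ by the gauge change $\phi=(u_3\nabla Y,0)$. So assume $u_3=0$. Then $f=nu_1Y$, $b=mu_2\nabla Y$ and $\sigma=\eta=0$. Moreover,
$$\Theta_{ij}=(u_1+wu_2)\big((\nabla_iY)e_j-(\nabla_jY)e_i\big),\qquad\Xi_{ij}=Ke_i\wedge e_j+e_i\wedge Ke_j,$$
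where $K=wu_1Y\,\mathrm{Id}-u_2\nabla^2Y$.

Diagonalising $K$ gives $|\Xi|^2=(n-2)|K|^2+(\operatorname{tr}K)^2$. Also $\|\nabla Y\|^2=\Lambda$ and $\|\nabla^2Y\|^2=\Lambda(\Lambda-m)$. Hence
$$\|\Theta\|^2=m\Lambda(u_1+wu_2)^2,\qquad\|\Xi\|^2=m\big[2nw^2u_1^2+4\Lambda wu_1u_2+\Lambda(\Lambda-m+1)u_2^2\big].$$
The second line of (13) equals $-m(1-w^2)\big(nu_1^2+(m-1)\Lambda u_2^2\big)$. Adding all terms,
$$\begin{aligned}I={}&n\big(\dot u_1+\tfrac\Lambda nu_0\big)^2+m\Lambda(\dot u_2-wu_0)^2+m\Big[\tfrac{\Lambda(\Lambda-n)}nu_0^2+2\Lambda\dot wu_0u_2\\&+(\Lambda-n+3nw^2)u_1^2+6\Lambda wu_1u_2+\Lambda(\Lambda-2m+2+mw^2)u_2^2\Big].\end{aligned} \tag{16}$$

*Suppose $\ell\ge2$.* Then $\Lambda\ge2n+2$. Since $2|\dot wu_0u_2|\le u_0^2+u_2^2$, the bracket in (16) is at least
$$\tfrac{2\Lambda}nu_0^2+(\Lambda-n+3nw^2)u_1^2+6\Lambda wu_1u_2+\Lambda(\Lambda-2n+3)u_2^2 .$$
This form is positive definite, because
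$$(\Lambda-n+3nw^2)(\Lambda-2n+3)>w^2(\Lambda+2n)(\Lambda-2n+3)\ge9\Lambda w^2 .$$
For the last step, $(\Lambda+2n)(\Lambda-2n+3)-9\Lambda$ equals $2n-8\ge0$ at $\Lambda=2n+2$ and increases from there. By Lemma 3.1 these types do not occur.

For $\ell=0,1$ we use the following consequence of (10). For compactly supported $\zeta$,
$$\int\dot w\,(w\zeta^2)^{\displaystyle\cdot}\varrho\,dx=m\int(1-w^2)w^2\zeta^2\varrho\,dx. \tag{17}$$

*Suppose $\ell=0$.* Only $u_1$ is present, and $I=n\dot u_1^2+mn(3w^2-1)u_1^2$. If $u_1(x_\circ)=0$, write $u_1=w\zeta$ with $\zeta$ smooth. Then $\dot u_1^2=w^2\dot\zeta^2+\dot w(w\zeta^2)^{\displaystyle\cdot}$, and (17) gives
$$\mathcal Q=n\int\big(w^2\dot\zeta^2+2mw^2u_1^2\big)\varrho\,dx .$$

*Suppose $\ell=1$.* Now $\Lambda=n$ and $\nabla_j\nabla Y=-Ye_j$. Adding $D(\varphi\nabla Y,0)$ changes $(u_0,u_1,u_2)$ by $(\dot\varphi,-\varphi,w\varphi)$. So we can achieve $u_1=0$ without changing $u_2(x_\circ)$. Then
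$$I=nu_0^2+mn\big[(\dot u_2-wu_0)^2+2\dot wu_0u_2+(3-m(1-w^2))u_2^2\big].$$
If $u_2(x_\circ)=0$, write $u_2=w\zeta$. We have the identity
$$(\dot u_2-wu_0)^2+2\dot wu_0u_2=w^2(\dot\zeta-u_0)^2+\dot w(w\zeta^2)^{\displaystyle\cdot}.$$
With (17), it gives
$$\mathcal Q=n\int\big(u_0^2+mw^2(\dot\zeta-u_0)^2+3mu_2^2\big)\varrho\,dx .$$

In each of the last two cases, Lemma 3.1 shows that an equivariant map $\mathcal C^0_\ell\to\mathcal E$ vanishes once it satisfies one linear condition. Thus $\mathcal C^0_0$ and $\mathcal C^0_1$ each occur at most once, and $\dim\mathcal E\le1+k$. Together with (8), this proves Theorem A. ∎

**Remark 3.2.** For $\mathfrak{so}(k)\subset\mathfrak{so}(k+1)$ the complement is $V=\mathbb R^k$. For $a_0=u_0\hat y$ and $a_j=u_1e_j$, formula (11) gives
$$I=n\big[(\dot u_1-wu_0)^2+2\dot wu_0u_1-m(1-w^2)u_1^2\big].$$
Fix $u_1\in C_c^\infty$ equal to 1 near $x_\circ$. Take $u_0=\epsilon^{-3/2}\varphi((x-x_\circ)/\epsilon)$, with $\varphi\ge0$ a bump function. Then $\mathcal Q\le C-c\,\epsilon^{-1/2}<0$ for small $\epsilon$. Projecting onto $\ker\delta$ along the gauge directions does not change $\mathcal Q$. So $\mathcal L$ has an additional negative eigenvalue.

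## 4. Pointwise linear estimates on the cylinder

Write $\xi=(y,z)\in\mathbb R^d$, and now let $\rho=e^{-|\xi|^2/4}$. Let $\mathbf L$ be the operator (5) for $W$ regarded as a connection on $\mathbb R^d$. Then
$$\mathbf L=\mathcal L_y+\mathcal O,\qquad\mathcal O=-\Delta_z+\tfrac12z\cdot\nabla_z,$$
and the two terms commute. On the $dy$-components, $\mathcal L_y=\mathcal L$. On the $dz$-components, $\mathcal L_y=-\Delta_W+\frac12y_iD_i+\frac12\ge\frac12$. The operator $\mathcal O$ has eigenvalue $j/2$ on Hermite polynomials of degree $j$.

By Theorem A, the nonpositive spectral subspace of $\mathbf L$ is
$$\mathcal N=\Big\{q(z)\psi_0+\sum_{i=1}^kp_i(z)\psi_i:\ q,p_i\text{ polynomials},\ \deg q\le2,\ \deg p_i\le1\Big\}.$$
Let $\Pi$ be the $L^2_\rho$-orthogonal projection onto $\mathcal N$. By (8), $\Pi D\phi=0$ for all $\phi\in H^1_\rho$.

**Lemma 4.1.** *There are $C_0\ge1$ and $\nu>0$ such that for all $\tau\ge0$:*

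*(i) $\|e^{-\tau\mathbf L}u\|_\infty\le C_0e^\tau\|u\|_\infty$.*

*(ii) If $|u|\le\langle\xi\rangle^3$ and $\Pi u=0$, then $|e^{-\tau\mathbf L}u|\le C_0e^{-\nu\tau}\langle\xi\rangle^3$.*

*Proof.* Let $H$ be $\mathcal L_y$ or $\mathcal O$, and call its variable $y$ in both cases. Its zeroth-order term is bounded and tends at infinity to a constant $V_\infty$, equal to $\frac12$ or $0$ respectively. Let $p\ge0$ and $\mu<V_\infty+p/2$. We claim that if $|u|\le\langle y\rangle^p$ and $u$ lies in the spectral subspace $\{H\ge\mu\}$, then
$$|e^{-\tau H}u|\le Ce^{-\mu\tau}\langle y\rangle^p. \tag{18}$$

By Kato's inequality, $U=|e^{-\tau H}u|$ is a subsolution of $\partial_\tau-\Delta+\frac12y\cdot\nabla+V(y)$, for a bounded function $V$ tending to $V_\infty$. Comparison with the Ornstein–Uhlenbeck semigroup proves (18) on bounded time intervals.

For $R$ large, $e^{-\mu\tau}\langle y\rangle^p$ is a supersolution on $\{|y|\ge R\}$. On $\{|y|\le R\}$, the bound $\|U\|_{L^2_\rho}\le Ce^{-\mu\tau}$ and the parabolic mean value inequality give $U\le Ce^{-\mu\tau}$. The maximum principle on $\{|y|\ge R\}$ now gives (18).

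For (i), apply (18) to $\mathcal L_y$ with $p=0$ and $\mu=-1$, and use that $e^{-\tau\mathcal O}$ contracts $L^\infty$.

For (ii), choose $\nu\in(0,\frac14]$ below the least positive eigenvalue of $\mathcal L_y$. Write
$$u=f_0(z)\psi_0+\sum f_i(z)\psi_i+u^\perp,$$
where $u^\perp(\cdot,z)$ is orthogonal to $\psi_0,\dots,\psi_k$ for each $z$. The coefficients are bounded by $C\langle z\rangle^3$. Since $\Pi u=0$, we have $f_0\in\{\mathcal O\ge\frac32\}$ and $f_i\in\{\mathcal O\ge1\}$. Apply (18) to $\mathcal O$ with $p=3$, taking $\mu=\frac54$ for $f_0$ and $\mu=1$ for $f_i$. The first two terms then contribute at most $Ce^{-\tau/4}\langle z\rangle^3$.

For fixed $z$, split $u(\cdot,z)$ into a part bounded by $C\langle y\rangle^3$ and a part bounded by $C\langle z\rangle^3$. Projecting off the bounded forms $\psi_0,\dots,\psi_k$ preserves both bounds. By (18) with $p=3$ and $p=0$,
$$|e^{-\tau\mathcal L_y}u^\perp|\le Ce^{-\nu\tau}\big(\langle y\rangle^3+\langle z\rangle^3\big).$$
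Applying $e^{-\tau\mathcal O}$ preserves this bound up to a constant. ∎

## 5. The renormalisation step

### 5.1. Set-up

Fix $\theta\in(0,\frac1{32}]$ with
$$C_0\theta^{2\nu}<\tfrac18,\qquad8C_0\theta<\tfrac18, \tag{19}$$
and put $S=-2\log\theta$ and $s_1=1-\theta^2$.

Fix a chart identifying a closed subset of $M$ with $\{|x|\le4\}\subset\mathbb R^d$, and a trivialisation of $P$ over it. Fix a smooth connection $A_*$ on $P$ that vanishes on $\{|x|\le3\}$. If $M=\mathbb R^d$, use the standard chart and $A_*=0$. Fix $\chi\in C_c^\infty(\{|x|<3\})$ with $\chi=1$ on $\{|x|\le2\}$. For an affine map $\Phi$ and a positive function $v(z)$, define
$$\mathcal A(\Phi,v)=A_*+\chi\,\Phi_*W_v .$$

A **parameter** $\mathsf p=(\Phi,B,\varepsilon)$ consists of:

* a number $0<\varepsilon\le\bar\varepsilon$, where $\bar\varepsilon$ will be chosen small;
* a map $\Phi(\xi)=x_0+\lambda E\xi$, where $E$ is a linear isometry from Euclidean space to $(\mathbb R^d,g(x_0))$, $0<\lambda\le\varepsilon^4$, and $|x_0|+2\lambda<1$;
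* if $l\ge1$, a symmetric $l\times l$ matrix $B$ with largest eigenvalue $\varepsilon$ and smallest eigenvalue at least $\varepsilon/2$.

If $l=0$, all terms involving $B$ or $z$ are omitted. From now on, constants may depend on $\theta$ and the fixed data, but not on $\mathsf p$ or the solution.

We work in the metric $g_\lambda=\lambda^{-2}g$ and the coordinates $\xi=\Phi^{-1}(x)$. Time is rescaled by $\lambda^{-2}$ and denoted by $s$. Put
$$A_{\mathsf p}=\mathcal A(\Phi,1+\langle Bz,z\rangle),\qquad h=\min\{1,\varepsilon^{3/2}\langle\xi\rangle^3\},$$
with $h=1$ outside the chart. The function $h^{1/3}$ is at least $\varepsilon^{1/2}$ and is $C\varepsilon^{1/2}$-Lipschitz. Hence
$$h(x)\le Ch(x')\big(1+\operatorname{dist}_{g_\lambda}(x,x')\big)^3. \tag{20}$$

A smooth connection $A_{\mathsf p}+a$ is **$\mathsf p$-close** if
$$|a|_{g_\lambda}\le\varepsilon^{1/3}h\ \text{ on }M,\qquad\|\Pi\,\Phi^*(\chi a)\|_\rho\le\varepsilon^{5/2}. \tag{21}$$

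As reference family on $0\le s\le s_1$ we use
$$\bar A(s)=\mathcal A(\Phi,v_s),\qquad v_s(z)=1-s+2s\operatorname{tr}B+\langle Bz,z\rangle .$$

**Proposition 5.1.** *If $\bar\varepsilon$ is small, the DeTurck flow (4) from any $\mathsf p$-close connection exists on $[0,s_1]$ and satisfies*
$$|a|+s^{1/2}|Da|\le C\varepsilon^{1/3}h. \tag{22}$$
*Its value at $s_1$ is $\mathsf p'$-close for a parameter $\mathsf p'$ with $|\bar A(s_1)-A_{\mathsf p'}|\le C\varepsilon^{1/2}$ and*
$$\lambda'=\theta\lambda(1+O(\varepsilon)),\quad|x_0'-x_0|\le C\lambda\varepsilon^{3/2},\quad|E'-E|\le C\varepsilon^{5/2},\quad\tfrac\varepsilon2\le\varepsilon'\le\varepsilon. \tag{23}$$
*If $l=0$, then $\varepsilon'=\varepsilon/2$. If $l\ge1$, then*
$$(B')^{-1}=B^{-1}+4\gamma S\,\mathrm{Id}+O(\varepsilon^{1/2}). \tag{24}$$

The proof occupies the rest of this section.

### 5.2. The residual and a first bound

Every function $v$ below is a quadratic polynomial comparable to $1+\varepsilon|z|^2$. From (2),
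$$|\partial_v^NW_v|\le C_N(|y|^2+v)^{-N-\frac12},\qquad|\partial_\xi^NW_v|\le C_N(|y|^2+v)^{-\frac12}\le C_N'\varepsilon^{-\frac12}\langle\xi\rangle^{-1}. \tag{25}$$
Consequently, if the coefficients of an affine map $R$ are within a small distance $\epsilon$ of those of the identity, then
$$|R^*W_v-W_v|\le C\epsilon\,\varepsilon^{-1/2}. \tag{26}$$

We first compute the residual of $W_{v_s}$ in the flat metric. Its $dz$-components vanish, because $\partial_vW_v$ is covariantly divergence-free in $y$. Since $W_{T-t}$ solves the flow on $\mathbb R^k$, its $dy$-components are
$$(-1+\Delta_zv_s-\partial_sv_s)\,\partial_vW_v+|\nabla v_s|^2\,\partial_v^2W_v=4|Bz|^2\,\partial_v^2W_v,$$
evaluated at $v=v_s$.

In the coordinates $\xi$, the metric $g_\lambda$ differs from the flat one by $O(\lambda|\xi|)$, and its derivatives are $O(\lambda)$. Where $\chi\ne1$ in the chart, we have $|\xi|\ge c/\lambda$. By (25), the metric, the cutoff and $A_*$ together contribute $O(\lambda\varepsilon^{-1/2})$. Thus
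$$\mathcal R=4\chi|Bz|^2\,\partial_v^2W_v\big|_{v=v_s}+O(\varepsilon^{7/2}). \tag{27}$$
The main term is $O(\min\{\varepsilon^2|z|^2,\varepsilon\})$. Hence $|\mathcal R|\le C\varepsilon^{1/2}h$. Likewise $\mathcal R=O(\varepsilon)$ in every $C^N$.

Write (4) as a heat equation for the connection Laplacian of $A_*$. For $s\le1$, its heat kernel satisfies
$$|K_s|+s^{1/2}|DK_s|\le Cs^{-d/2}e^{-\operatorname{dist}^2/(Cs)}.$$
This bound is uniform in $\lambda$, since it is the rescaled short-time bound for the fixed metric $g$.

As long as $|a|\le1$, the remaining terms of (4) are bounded by $C(|a|+|Da|)+|\mathcal R|$. Put $N(s)=\sup_Mh^{-1}(|a|+s^{1/2}|Da|)$. Duhamel's formula and (20) give
$$N(s)\le C\varepsilon^{1/3}+C\int_0^s\big((s-s')^{-1/2}+s'^{-1/2}\big)N(s')\,ds' .$$
Multiplying by $e^{-Ls}$ with $L$ large and taking suprema absorbs the integral. This proves (22). For small $\bar\varepsilon$ the assumption $|a|\le1$ is improved, so the solution exists on $[0,s_1]$.

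### 5.3. Contraction

Let $\tilde h=\min\{1,\varepsilon^{3/2}\langle\xi/\theta\rangle^3\}$, extended by 1. We claim that, for small $\bar\varepsilon$,
$$\theta\,|a(s_1)|_{g_\lambda}\le\tfrac18\varepsilon^{1/3}\tilde h\quad\text{on }M. \tag{28}$$

Suppose not. Then there are parameters with $\varepsilon_j\to0$, solutions $a^{(j)}$, and points $x_j$ at which (28) fails. Put
$$\hat a_j=\frac{a^{(j)}}{\varepsilon_j^{1/3}h_j(x_j)} .$$
By (20) and (22), $|\hat a_j|+s^{1/2}|D\hat a_j|\le C(1+\operatorname{dist}(\cdot,x_j))^3$. The pointed manifolds $(M,g_{\lambda_j},x_j)$ converge to $\mathbb R^d$. In the equation for $\hat a_j$, the residual is locally $O(\varepsilon_j^{1/6})$ and the nonlinear terms are locally $O(s^{-1/2}\varepsilon_j^{1/3})$.

Pass to a subsequence along which the reference connections converge locally smoothly. We may also assume that $\hat a_j$ converges locally uniformly for $0<s\le s_1$, and that $\hat a_j(0)$ converges weak-$*$ in $L^\infty_{\rm loc}$. The limit $\hat a$ is the unique polynomially bounded solution of the limiting linear equation with the limiting initial data.

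Finally, we may assume that $\tilde h_j(x_j)/h_j(x_j)\to\varkappa\in[1,\theta^{-3}]$. At the limiting base point,
$$\theta|\hat a(s_1)|\ge\varkappa/8. \tag{29}$$
When $x_j$ lies in the chart, let $\xi_j=(y_j,z_j)$ be its coordinates. After passing to a further subsequence, one of three cases holds.

*Core: $\xi_j\to\xi_\infty$.* The limiting background is $W_{1-s}$, and $|\hat a(0)|\le\langle\xi\rangle^3/\langle\xi_\infty\rangle^3$. Also $\Pi\hat a(0)=0$, by (21) and because $\varepsilon^{5/2}=o(\varepsilon^{1/3}\varepsilon^{3/2})$. Lemma 4.1(ii) at time $S$ gives
$$\theta|\hat a(s_1,\xi_\infty)|\le C_0\theta^{2\nu}\frac{\langle\xi_\infty/\theta\rangle^3}{\langle\xi_\infty\rangle^3}=C_0\theta^{2\nu}\varkappa .$$

In the other two cases $h_j(x_j)^{1/3}/\varepsilon_j^{1/2}\to\infty$. The Lipschitz bound on $h_j^{1/3}$ then shows that $h_j/h_j(x_j)\to1$ locally uniformly. So $|\hat a(0)|\le1$.

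*Neck: $|z_j|\to\infty$, $y_j$ converges, and $\langle B_jz_j,z_j\rangle\to\zeta\in[0,\infty)$.* After translating in $z$, the limiting background is $W_{1+\zeta-s}$. Lemma 4.1(i), in the similarity variables of this solution, gives
$$|\hat a(s_1)|\le C_0\Big(\frac{1+\zeta}{\theta^2+\zeta}\Big)^{3/2}.$$
We may assume that $\varepsilon_j|\xi_j|^2\to\zeta'\in[\zeta,2\zeta]$. Then, also when $\zeta=0$,
$$\varkappa=\Big(\frac{\max(1,\zeta')}{\max(\theta^2,\zeta')}\Big)^{3/2}\ge\frac18\Big(\frac{1+\zeta}{\theta^2+\zeta}\Big)^{3/2}.$$
Hence $\theta|\hat a(s_1)|\le8C_0\theta\varkappa$.

*Exterior: $|y_j|^2+\langle B_jz_j,z_j\rangle\to\infty$, or $x_j$ lies outside the chart.* By (25) the limiting background is flat. So $\hat a$ solves the heat equation, and $\theta|\hat a(s_1)|\le\theta\le\theta\varkappa$.

By (19), each case contradicts (29). This proves (28).

### 5.4. The nonpositive modes

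Let $u(\tau)$, $0\le\tau\le S$, be the form $\Phi^*(\chi a)$ in the similarity variables of $W_{1-s}$. Test its equation against $\rho\psi$ with $\psi\in\mathcal N$. By (22), $|a|+s^{1/2}|Da|\le C\varepsilon^{11/6}\langle\xi\rangle^3$. There are four errors.

1. The coefficients of the linear operator in (4) differ from those for $W_{1-s}$ on flat space by $O(\varepsilon\langle\xi\rangle^2)$, and so do their derivatives. After integration by parts this contributes $O(\varepsilon^{17/6})$.
2. The nonlinear terms contribute $O(s^{-1/2}\varepsilon^{11/3})$.
3. The cutoff contributes $O(e^{-c/\lambda^2})$.
4. Replacing $v_s$ by $1-s$ in (27), and dropping the remainder there, contributes $O(\varepsilon^3)$.

In similarity variables the main part of the residual is $4|Bz|^2W''$, where $W''=\partial^2_vW_v|_{v=1}$. The form $W''$ is orthogonal to $\psi_1,\dots,\psi_k$ by parity in $y$. By the definition of $\gamma$, we have $\langle W'',\psi_0\rangle_\rho=-\gamma\|\psi_0\|_\rho^2$. Therefore
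$$\frac d{d\tau}\Pi u+\mathbf L\Pi u=-4\gamma|Bz|^2\psi_0+\mathsf e(\tau),\qquad\int_0^S\|\mathsf e\|_\rho\,d\tau\le C\varepsilon^{17/6}.$$

Initially $\|\Pi u\|_\rho\le\varepsilon^{5/2}$. On $\mathcal N$, the operator $\mathbf L$ acts by $q\mapsto(\mathcal O-1)q$ and $p_i\mapsto(\mathcal O-\frac12)p_i$. Solving this finite-dimensional system gives $\Pi u(S)=q\psi_0+\sum p_i\psi_i$, where
$$q(z)=q_0-4\gamma S|Bz|^2+\tilde q(z),\qquad q_0=O(\varepsilon^2), \tag{30}$$
and all coefficients of the polynomials $\tilde q$ and $p_i$ are $O(\varepsilon^{5/2})$.

### 5.5. The new parameter

Put $\tilde\Phi(\xi)=\Phi(\theta\xi)$, and use the coordinates given by $\tilde\Phi$. In them, $\tilde h=\min\{1,\varepsilon^{3/2}\langle\xi\rangle^3\}$. We have $u(S)=\tilde\Phi^*(\chi a(s_1))$ and $\bar A(s_1)=\mathcal A(\tilde\Phi,\tilde v)$, with
$$\tilde v=1+2s_1\theta^{-2}\operatorname{tr}B+\langle Bz,z\rangle .$$

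We absorb $q$ into the profile and $p=(p_i)$ into a rigid motion. Put $\hat v=\tilde v+q$. Write $p(z)=p(0)+Lz$, and let $R$ be the time-one flow of the Killing field $X=(p(z),-L^{\mathsf T}y)$. Define
$$Z=R^*W_{\hat v}-W_{\tilde v}.$$
Since $|q|\le C\varepsilon^2\langle z\rangle^2\le C\varepsilon\tilde v$, the bounds (25) and (26) give
$$|Z|\le C\min\{\varepsilon^2\langle z\rangle^2,\varepsilon\}+C\varepsilon^2\le C\varepsilon^{1/2}\tilde h. \tag{31}$$

Cartan's formula gives $\operatorname{Lie}_XW=\sum p_i\psi_i+D(X\lrcorner W)$. By Taylor expansion,
$$Z=q\psi_0+\sum p_i\psi_i+D(X\lrcorner W)+O(\varepsilon^3\langle\xi\rangle^4).$$
Since $\Pi$ annihilates gauge directions,
$$\Pi Z=\Pi u(S)+O(\varepsilon^3). \tag{32}$$

Complete the square: $\hat v=\mu^2+\langle B'(z-z_0),z-z_0\rangle$ with $\mu>0$. By (30),
$$\mu=1+O(\varepsilon),\qquad z_0=O(\varepsilon^{3/2}),\qquad B'=B-4\gamma SB^2+O(\varepsilon^{5/2}).$$
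If $l\ge1$, this gives (24). The eigenvalues of $(B')^{-1}$ then lie in $[\varepsilon^{-1}+3\gamma S,\ 2\varepsilon^{-1}+5\gamma S]$. So the largest eigenvalue $\varepsilon'$ of $B'$ lies in $[\varepsilon/2,\varepsilon]$, and the smallest is at least $\varepsilon'/2$. This is where the sign $\gamma>0$ is used. If $l=0$, put $\varepsilon'=\varepsilon/2$.

By the scaling of (2), $\tilde\Phi_*R^*W_{\hat v}$ is the push-forward of $W_{1+\langle B'z,z\rangle}$ under the map
$$\xi\longmapsto\tilde\Phi\big(R^{-1}((0,z_0)+\mu\xi)\big)=x_0'+\lambda'E''\xi .$$
Here $\lambda'=\theta\mu\lambda$, and $E''$ is an isometry for $g(x_0)$. Orthonormalise $E''$ with respect to $g(x_0')$ to obtain $E'=E''+O(\lambda)$, and put $\Phi'(\xi)=x_0'+\lambda'E'\xi$.

Then (23) holds. Since $\lambda'\le\lambda/16\le(\varepsilon')^4$ and $|x_0'-x_0|\le\lambda$, the triple $\mathsf p'=(\Phi',B',\varepsilon')$ is a parameter. By (26), the new perturbation is
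$$a'=\bar A(s_1)+a(s_1)-A_{\mathsf p'}=a(s_1)-\chi\tilde\Phi_*Z+O(\varepsilon^{7/2}).$$
In particular $|\bar A(s_1)-A_{\mathsf p'}|\le C\varepsilon^{1/2}$.

It remains to check (21) for $a'$. The affine map $\tilde\Phi^{-1}\Phi'$ is within $O(\varepsilon)$ of the identity. Hence
$$(\varepsilon')^{1/3}h'\ge\big(2^{-11/6}-O(\varepsilon)\big)\varepsilon^{1/3}\tilde h\ge\tfrac14\varepsilon^{1/3}\tilde h .$$
By (28) and (31), $|a'|_{g_{\lambda'}}\le(\frac18+C\varepsilon^{1/6})\varepsilon^{1/3}\tilde h$. This gives the first condition.

By (32), $\Pi\tilde\Phi^*(\chi a')=O(\varepsilon^3)$. To replace $\tilde\Phi$ by $\Phi'$, move the change of variables onto the test forms $\rho\psi$. They change by $O(\varepsilon)$ times a Gaussian, while $a'=O(\varepsilon^{11/6}\langle\xi\rangle^3)$. So
$$\|\Pi\,\Phi'^*(\chi a')\|_\rho\le C\varepsilon^{17/6}\le(\varepsilon')^{5/2}.$$
This proves Proposition 5.1. ∎

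## 6. Proof of Theorem B

Let $\mathcal U$ be the set of smooth connections $A_0$ such that $\sup_M|A_0-A_{\mathsf p}|_{g_\lambda}<\varepsilon^3$ for some parameter $\mathsf p$. This set is nonempty and $C^0$-open. For small $\bar\varepsilon$, each such $A_0$ is $\mathsf p$-close.

**Iteration.** Apply Proposition 5.1 repeatedly. We obtain parameters $\mathsf p_j$, with centres $x_j$ and frames $E_j$, at times $t_0=0$ and $t_{j+1}=t_j+s_1\lambda_j^2$. Concatenating the DeTurck flows gives $\mathsf g(t)^*A(t)$, where $A$ solves (1) on $[0,T)$ and $T=\lim t_j$. By (23), $T$ is finite, the points $x_j$ converge to some $x_*$, and
$$T-t_j=\lambda_j^2(1+O(\varepsilon_j)),\qquad|x_j-x_*|\le C\lambda_j\varepsilon_j^{3/2}. \tag{33}$$

In the following asymptotics, constants may depend on $A_0$. If $l=0$, then $\varepsilon_j=2^{-j}\varepsilon_0$ and $\lambda_j\simeq\theta^j$. Hence $\varepsilon_j^{1/3}\simeq(T-t_j)^\kappa$ with $\kappa=\log2/(3S)$.

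If $l\ge1$, then (24) first gives $\varepsilon_j\simeq1/j$. Summing (24) and using (23) then gives
$$B_j^{-1}=4\gamma Sj\,\mathrm{Id}+O(j^{1/2}),\qquad|\log(T-t_j)|=Sj+O(\log j). \tag{34}$$
In both cases the frames converge, with $|E_j-E_\infty|\le C\varepsilon_j^{3/2}$.

**Higher derivatives.** We measure derivatives in the rescaled metric of each step. By (22), the bounds on $\mathcal R$, and interior parabolic estimates, $a(s_1)=O(\varepsilon_j^{1/3})$ in every $C^N$.

The form $\bar A(s_1)-A_{\mathsf p_{j+1}}$ is $O(\varepsilon_j^{1/2})$ in $C^0$ and bounded in every $C^N$. By interpolation it is $O(\varepsilon_j^{1/3})$ in every $C^N$. So from the second step on, the initial perturbation is $O(\varepsilon_j^{1/3})$ in every $C^N$. Schauder estimates then give
$$\|a(s)\|_{C^N(M,g_{\lambda_j})}\le C_N\varepsilon_j^{1/3}\qquad(0\le s\le s_1,\ j\ge1). \tag{35}$$

**Proof of (b).** Use the coordinates $x=x_*+E_\infty(y,z)$. Let $t=t_j+\lambda_j^2s$. In the coordinates defined by $(x_j,E_j)$, the reference connection on $\{|x|\le2\}$ is $W_{v'}$, with
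$$v'=\lambda_j^2(1-s+2s\operatorname{tr}B_j)+\langle B_jz,z\rangle .$$
By (33) and (34), $v'/v=1+O(\varepsilon_j^{1/2})$ uniformly, where $v$ is given by (3).

By (25) and (26), the reference connection therefore differs from $W_{v(\cdot,t)}$ by $O(\varepsilon_j^{1/2})$ in the rescaled $C^0$ norm. By interpolation the difference is $O(\varepsilon_j^{1/3})$ in every $C^N$. Together with (35), this proves (b).

**Proof of (a).** By (25) and (35), $(T-t)|F_{A(t)}|\to0$ uniformly outside every neighbourhood of $x_*$.

Near $x_*$ we use (b). For each $z$, the $dy\wedge dy$ part of $F_{W_v}$ has supremum $v(z,t)^{-1}\sup|F_W|$. The remaining part is $o((T-t)^{-1})$. Hence $(T-t)\sup|F_{A(t)}|\to\sup|F_W|>0$, and $T$ is the maximal time.

The Bochner formula gives $(\partial_t-\Delta)|F|\le C(1+|F|)|F|$ weakly. Away from $x_*$ and for $t$ near $T$, we have $C(1+|F|)\le\frac1{2(T-t)}$. So $(T-t)^{1/2}|F|$ is a subsolution of the heat equation there. It is $O((T-t)^{-1/2})$, hence locally integrable up to time $T$. The $L^1$ mean value inequality shows that it is locally bounded.

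Thus $C(1+|F|)\le C'(T-t)^{-1/2}$ locally, and $e^{2C'\sqrt{T-t}}|F|$ is an integrable subsolution. The mean value inequality now shows that $|F|$ is locally bounded away from $x_*$.

**Proof of (c).** Let $M=\mathbb R^k$, and take $\Phi=\lambda\,\mathrm{Id}$ with $\lambda=\varepsilon^4$. By (25), $|\Phi_*W-A_{\mathsf p}|_{g_\lambda}=O(\varepsilon^{7/2})$. So $\|A_0-W\|_\infty<\varepsilon^3/2$ implies $\Phi_*A_0\in\mathcal U$. The conclusions are invariant under scaling, so we may enlarge $\mathcal U$ by all its dilates. Then $W\in\mathcal U$.

After undoing the dilation, (33) gives $T=1+O(\varepsilon)$ and $x_*=O(\varepsilon^{3/2})$, with uniform constants. Since $l=0$ and the metric is flat, $E_j=\mathrm{Id}$ for all $j$. Estimate (35) is global, and removing the cutoff costs $O(\varepsilon_j^{7/2})$. So (b) holds on all of $\mathbb R^k$.

**Proof of (d).** Let $M$ be closed and let $A$ be any smooth connection. Fix a small $\varepsilon$, and take $B=\varepsilon\,\mathrm{Id}$, $x_0=0$ and a frame $E$. By (25) there is a smooth compactly supported form $Z$ on $\mathbb R^d$ with $|Z-W_{1+\varepsilon|z|^2}|\le\varepsilon^4$.

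Let $\lambda\to0$. Since $|A-A_*|_{g_\lambda}=O(\lambda)$, the connection $A+\Phi_*Z$ lies in $\mathcal U$ for small $\lambda$. Moreover $\|\Phi_*Z\|_{W^{1,p}(M,g)}=O(\lambda^{d/p-2})$, which tends to zero for $p<d/2$. ∎
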